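\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage[all]{xy}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Hi}{H^\infty}
\newcommand{\ox}{\otimes}
\newcommand{\pox}{\mathbin{\widehat{\otimes}}}
\newcommand{\x}{\times}

\title{Holomorphic storage and the approximation property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Whether the bounded holomorphic functions on a complex manifold form a Banach
space with the approximation property is an old question. To our knowledge, no
manifold of finite dimension has been known for which they do not.

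This paper constructs two: an open Riemann surface, and a bounded pseudoconvex
domain in $\C^2$. In each case $\Hi$ contains a complemented copy of the dual of
every separable Banach space. The case of the unit disc is not settled here.

The method is taken from differential storage categories, where one
differentiates a universal non-linear map in order to split it linearly, and then
recovers tensor products from the splitting. We first develop this for bounded
holomorphic maps. It shows that the space of bounded Dirichlet series fails the
approximation property, and it answers Mujica's 1991 question on the bounded
approximation property in the negative. The surface is then obtained by
differentiating at a singular point of a curve.
\end{abstract}

\section{Introduction}

Grothendieck \cite{Gro} observed that much of the theory of tensor products and
traces turns on one condition on a Banach space: that its identity can be
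approximated, uniformly on compact sets, by operators of finite rank. Enflo
\cite{Enf} found the first space without this approximation property, and
Szankowski \cite{Sza} showed that $B(\ell_2)$ lacks it too. This left $\Hi$ as the
best known classical space whose status was undecided. For the disc the problem
is discussed in \cite{Pel}, and Bourgain and Reinov \cite{BR} established the
property up to a logarithmic factor. The same question arises for the bounded
holomorphic functions on any complex manifold $U$. For open subsets of Banach
spaces it was studied by Mujica \cite{Muj}.

The negative answers of which we are aware all concern balls of infinite
dimension, and come from a single Taylor coefficient. Milne \cite{Mil} used the
linear coefficient to make any Banach space a complemented subspace of a uniform
algebra. Similarly, the spaces of homogeneous polynomials on $X$ are complemented
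in $\Hi(B_X)$, and for $X=\ell_p$ with $1<p<\infty$ some of them fail the
approximation property \cite{DM}. This argument does not reach $c_0$, whose spaces
of polynomials all have the property. Nor does it reach any manifold of finite
dimension, where a Taylor coefficient ranges over a finite dimensional space.

Our approach follows the work of Blute, Cockett and Seely \cite{BCS} on Cartesian
differential storage categories. There a universal map $\varphi\colon A\to S(A)$
turns arbitrary maps out of $A$ into linear maps out of $S(A)$. The derivative of
$\varphi$ at zero, called the codereliction, makes $A$ a linear retract of $S(A)$.
Since $S$ carries products to tensor products, $A\ox B$ is then a retract of
$S(A\x B)$. Holomorphic maps between balls cannot be added, so the theorems of
\cite{BCS} do not apply literally, but the argument does, and Section
\ref{storage} carries it out with norms. Its ingredients have a history in
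analysis: the holomorphic $S$, its relation to products and the splitting for a
ball are in \cite{Muj}, and Godefroy and Kalton \cite{GK} differentiated the
universal Lipschitz map to similar effect.

Section \ref{balls} draws the consequences for products of balls. One is that
$\Hi(B_{c_0})$, the space of bounded Dirichlet series, fails the approximation
property. The other concerns the predual $S(B_X)$ of $\Hi(B_X)$. Mujica proved that
it inherits the approximation property and the metric approximation property from
$X$, and asked whether it inherits the bounded one. We show that it does not. An
affirmative answer for separable $X$ is asserted in \cite{Cal}, although the later
paper \cite{ADGM} records the question as open. Our example is separable, so that
assertion cannot hold as stated.

The passage to finite dimensions occupies Section \ref{surfaces}. To construct the
codereliction of a ball one needs only finitely many discs through its centre,
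provided one remembers that the derivatives along them depend linearly on the
direction. These discs form a singular curve. We show that the linear dependence
survives, approximately, when the singularity is smoothed. Every finite
dimensional space thus becomes a retract of $S(Y)$ for some Riemann surface $Y$,
with a universal constant, and joining these surfaces gives the main result,
Theorem \ref{main}. The idea that a highly branched surface can imitate several
variables is due to Cole, who used it to refute the corona theorem for Riemann
surfaces \cite[Chapter 4]{Gam}; see also \cite{Lar}.

It should be said that we do not decide the problem for the disc, or for the balls
and polydiscs of finite dimension. Our surface is far from planar, and we have no
control over the boundary of our domain.

Throughout, Banach spaces are complex and non-zero, $B_X$ is the open unit ball of
$X$, $\D=B_\C$, and $\pox$ is the projective tensor product. Manifolds are complex,
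and in Sections \ref{storage} and \ref{balls} they may be modelled on Banach
spaces. We keep the notation $S$, $\varphi$, $\eta$ of \cite{BCS}; analysts will
know $S(U)$ as $G^\infty(U)$.

\section{Holomorphic storage}\label{storage}

The aim of this section is to obtain a calculus for showing that a Banach space is
a retract of $S(U)$. We start from the universal property, then introduce
coderelictions, and finally show that they can be tensored.

\subsection{Classifying bounded holomorphic maps}

For a manifold $U$, let $\varphi(u)\in\Hi(U)^*$ be evaluation at $u$, and let $S(U)$
be the closed linear span of these functionals. We shall use the standard fact
that a bounded map into a Banach space is holomorphic as soon as its composites
with a norming space of functionals are. In particular $\varphi\colon U\to S(U)$
is holomorphic.

\begin{lemma}[Mujica]\label{classify}
~
\begin{enumerate}[(i)]
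\item For each bounded holomorphic $g\colon U\to X$ there is a unique bounded linear
$g^\sharp$ making
$$\xymatrix{U\ar[r]^g\ar[d]_\varphi & X\\ S(U)\ar@{..>}[ur]_{g^\sharp}}$$
commute, and $\|g^\sharp\|=\|g\|_\infty$. In particular $S(U)^*=\Hi(U)$.
\item There is a linear contraction $m\colon S(U)\pox S(V)\to S(U\x V)$ with
$m(\varphi(u)\ox\varphi(v))=\varphi(u,v)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\alpha=\sum a_i\varphi(u_i)$ and $\beta=\sum b_j\varphi(v_j)$ be finite sums.
\begin{enumerate}[(i)]
\item For $\xi\in X^*$ we have
$|\xi(\sum a_ig(u_i))|=|\alpha(\xi\circ g)|\le\|\alpha\|\,\|\xi\|\,\|g\|_\infty$. So
$\alpha\mapsto\sum a_ig(u_i)$ is well defined and has norm at most $\|g\|_\infty$.
The reverse inequality holds as $\|\varphi(u)\|=1$, and uniqueness holds by density.
\item For $f\in\Hi(U\x V)$,
$$\Big|\sum_{i,j}a_ib_jf(u_i,v_j)\Big|\le\|\alpha\|\sup_u\Big|\sum_jb_jf(u,v_j)\Big|
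\le\|\alpha\|\,\|\beta\|\,\|f\|_\infty .$$
So $(\alpha,\beta)\mapsto\sum a_ib_j\varphi(u_i,v_j)$ is a well defined bilinear
contraction.\qedhere
\end{enumerate}
\end{proof}

A holomorphic map $h\colon U\to V$ therefore induces a contraction
$S(h)=(\varphi\circ h)^\sharp$, functorially in $h$.

\subsection{Codereliction}

In \cite{BCS} a codereliction splits the linear map classifying an identity. We
shall need to split other maps as well.

\begin{definition}
A {\bf codereliction} for a bounded holomorphic map $g\colon U\to X$ is a bounded
linear map $\eta\colon X\to S(U)$ with $g^\sharp\circ\eta=1_X$. Equivalently,
$$\eta(x)(\xi\circ g)=\xi(x)\qquad\mbox{for all $x\in X$ and $\xi\in X^*$.}$$
We say that $U$ {\bf stores} $X$, {\bf with constant} $K$, in case there are such $g$
and $\eta$ with $\|g\|_\infty\|\eta\|\le K$.
\end{definition}

Call $X'$ a {\bf retract} of $X$, with constant $L$, when its identity factors
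through $X$ by linear maps whose norms have product at most $L$. By Lemma
\ref{classify}, $U$ stores $X$ exactly when $X$ is a retract of $S(U)$, with the same
constant. Thus a manifold stores the retracts of any space which it stores. By
functoriality, it also stores whatever its holomorphic retracts store, with the
same constant.

\begin{lemma}\label{basic}
~
\begin{enumerate}[(i)]
\item $B_X$ stores $X$ with constant $1$;
\item $\D$ stores $\ell_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
~
\begin{enumerate}[(i)]
\item Let $g$ be the inclusion and let $\eta=D\varphi(0)$, which is a contraction by
Cauchy's estimate. Differentiating $g^\sharp\circ\varphi=g$ at $0$ gives
$g^\sharp\circ\eta=1_X$.
\item Take an interpolating sequence $(z_k)$ in $\D$. By P.~Beurling's theorem
\cite[Theorem VII.2.1]{Gar} there are $g_k\in\Hi(\D)$ with $g_k(z_j)=\delta_{jk}$ and
$\sup_z\sum_k|g_k(z)|<\infty$. Then $g=(g_k)\colon\D\to\ell_1$ is bounded and
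holomorphic, and $\eta(e_k)=\varphi(z_k)$ defines a codereliction.\qedhere
\end{enumerate}
\end{proof}

Storing a sum of finite dimensional spaces has a strong effect on $\Hi$. The
compactness argument which shows this is Johnson's \cite{Joh}.

\begin{proposition}\label{duals}
Let $Z_1\subseteq Z_2\subseteq\cdots$ be finite dimensional subspaces of $Z$ with
dense union. If $U$ stores $(\sum Z_n)_{\ell_1}$, then $\Hi(U)$ has a complemented
subspace isomorphic to $Z^*$.
\end{proposition}

\begin{proof}
On taking adjoints, $(\sum Z_n^*)_{\ell_\infty}$ is a retract of $\Hi(U)$. Send
$\xi\in Z^*$ to the sequence of its restrictions to the $Z_n$. In the other
direction, fix a free ultrafilter $\mathcal U$ on the integers, and send a bounded
sequence $(\xi_n)$ to the functional $z\mapsto\lim_{\mathcal U}\xi_n(z)$, defined first
on $\bigcup Z_n$. These are linear contractions whose composite is the identity of
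$Z^*$.
\end{proof}

The approximation property passes to retracts. We shall therefore use this
proposition with $Z$ the trace class, for which $Z^*=B(\ell_2)$ fails the property
by \cite{Sza}.

\subsection{Tensor representation}

The retraction which produces tensor products in \cite{BCS} takes the following
form.

\begin{proposition}\label{tensor}
If $U_i$ stores $X_i$ with constant $K_i$, for $i=1,2$, then $U_1\x U_2$ stores
$X_1\pox X_2$ with constant $K_1K_2$.
\end{proposition}

\begin{proof}
Given $g_i$ with coderelictions $\eta_i$, put $g(u,v)=g_1(u)\ox g_2(v)$ and
$\eta=m\circ(\eta_1\ox\eta_2)$. The maps $g^\sharp\circ m$ and
$g_1^\sharp\ox g_2^\sharp$ agree on each $\varphi(u)\ox\varphi(v)$, so they are equal.
Hence
$$g^\sharp\circ\eta=(g_1^\sharp\circ\eta_1)\ox(g_2^\sharp\circ\eta_2)=1.$$
Finally $\|g\|_\infty\le\|g_1\|_\infty\|g_2\|_\infty$ and
$\|\eta\|\le\|\eta_1\|\,\|\eta_2\|$.
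\end{proof}

\section{Storage on products of balls}\label{balls}

The ball of a $c_0$-sum splits off any finite number of factors, and so stores all
their tensor products. Tensor products can approximate much worse than their
factors. In this section we exploit this twice, first for the predual of $\Hi$ and
then for $\Hi$ itself.

\subsection{Approximation constants}

Let $\lambda(X)\in[1,\infty]$ be the infimum of those $\lambda$ for which $1_X$ is a
pointwise limit of a net of finite rank operators of norm at most $\lambda$. The
{\bf bounded approximation property} says that $\lambda(X)<\infty$, and the
{\bf metric approximation property} that $\lambda(X)=1$. If $X'$ is a retract of $X$
with constant $L$, then $\lambda(X')\le L\lambda(X)$.

The next lemma rests on Grothendieck's trace duality, and may well be folklore.

\begin{lemma}\label{product}
$\lambda(X\pox Y)\ge\lambda(X)\lambda(Y)$.
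\end{lemma}

\begin{proof}
Call a finite family of pairs $(x_i,\xi_i)\in X\x X^*$ a {\em test} if
$$\Big|\sum_i\xi_i(Tx_i)\Big|\le\|T\|\qquad\mbox{for every finite rank $T\colon X\to X$,}$$
and call $|\sum\xi_i(x_i)|$ its value. Every value is at most $\lambda(X)$.
Conversely, if $0<\lambda<\lambda(X)$, the Hahn--Banach theorem separates $1_X$ from
the finite rank operators of norm at most $\lambda$ by a functional continuous for
pointwise convergence. After scaling, this is a test of value greater than
$\lambda$. So $\lambda(X)$ is the supremum of the values of tests.

It now suffices to show that if $(x_i,\xi_i)$ and $(y_j,\zeta_j)$ are tests, then so
is $(x_i\ox y_j,\xi_i\ox\zeta_j)$, as the values multiply. Let $T$ be a finite rank
operator on $X\pox Y$, and define a finite rank operator on $X$ by
$$T'x=\sum_j(1\ox\zeta_j)\,T(x\ox y_j).$$
For unit vectors $x\in X$ and $\xi\in X^*$, the operator $Wy=(\xi\ox1)T(x\ox y)$ on $Y$
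has finite rank and norm at most $\|T\|$. Thus
$|\xi(T'x)|=|\sum_j\zeta_j(Wy_j)|\le\|T\|$, and $\|T'\|\le\|T\|$. Therefore
$$\Big|\sum_{i,j}(\xi_i\ox\zeta_j)\,T(x_i\ox y_j)\Big|=\Big|\sum_i\xi_i(T'x_i)\Big|\le\|T\|.
\qedhere$$
\end{proof}

\subsection{Mujica's problem}

For $c_0$-sums we can say exactly when the predual has the bounded approximation
property.

\begin{theorem}\label{mujica}
Let $X=c_0(Y)$. Then $S(B_X)$ has the bounded approximation property if and only if
$Y$ has the metric approximation property. Consequently there is a separable $X$
with the bounded approximation property for which $S(B_X)$ fails it.
\end{theorem}

\begin{proof}
For each $n$, the product $B_Y^n$ is a holomorphic retract of $B_X$. By Lemma
\ref{basic} and Proposition \ref{tensor}, $B_X$ stores the $n$-fold projective tensor
power of $Y$ with constant $1$. By Lemma \ref{product},
$$\lambda(S(B_X))\ge\lambda(Y)^n\qquad\mbox{for every $n$.}$$
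So if $\lambda(S(B_X))$ is finite then $\lambda(Y)=1$. Conversely, truncating to
finitely many coordinates shows that $\lambda(X)=\lambda(Y)$, and by
\cite[Section 5]{Muj} the metric approximation property passes from $X$ to $S(B_X)$.

For the last statement we use two known results. There is a separable space with
the bounded approximation property whose dual fails the approximation property
\cite{Lin,Enf}. Such a space has an equivalent norm without the metric
approximation property \cite{FJ}. Take this for $Y$, so that
$1<\lambda(X)=\lambda(Y)<\infty$.
\end{proof}

\begin{remark}
The same question is asked in \cite{ADGM} for the space $\mathcal G_0(B_X)$ which
classifies holomorphic Lipschitz maps vanishing at $0$. The same $X$ answers it.
Indeed $g(x)=x_1\ox\cdots\ox x_n$ has Lipschitz constant at most $n$ on $B_X$. Let
$\eta(y_1\ox\cdots\ox y_n)$ be the corresponding mixed derivative at $0$ of the
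universal map. It sends $f$ to the coefficient of $z_1\cdots z_n$ in
$h(z)=f(z_1y_1,\dots,z_ny_n,0,\dots)$, and it is a right inverse to the linear map
classifying $g$. If the $y_i$ are unit vectors and $f$ has Lipschitz constant $1$,
then $|\sum z_i\partial_ih|\le1$ on $\D^n$, so this coefficient has modulus at most
$1/n$. Hence $\|\eta\|\le1/n$, and again $\lambda(\mathcal G_0(B_X))\ge\lambda(Y)^n$.
\end{remark}

\subsection{Bounded Dirichlet series}

Bohr's correspondence identifies $\Hi(B_{c_0})$ isometrically with the space
$\mathcal H^\infty$ of Dirichlet series which define bounded holomorphic functions on
the right half plane \cite{HLS}. To treat it we need an observation of Cabello
S\'anchez, P\'erez-Garc\'ia and Villanueva \cite{CPV}, whose short proof we include.
Here $K_G$ is the complex Grothendieck constant.

\begin{lemma}\label{hilbert}
Each $\ell_2^n$ is a retract of $c_0\pox c_0$ with constant $K_G$.
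\end{lemma}

\begin{proof}
Put $A=\{-1,1\}^n$, with its uniform probability and coordinate functions $r_i$. It
suffices to work in $\ell_\infty(A)\pox\ell_\infty^n$. Send $a\in\ell_2^n$ to
$\sum a_i\,r_i\ox e_i$. The $(\omega,i)$ entry of this matrix is the inner product of
$(a_jr_j(\omega))_j$ with $e_i$, so by Grothendieck's inequality its projective norm
is at most $K_G\|a\|_2$. The bilinear map
$(f,x)\mapsto(x_i\,\mathbb E[fr_i])_i$ into $\ell_2^n$ is a contraction by Bessel's
inequality, and it sends $(r_i,e_i)$ to $e_i$.
\end{proof}

\begin{theorem}\label{dirichlet}
$\mathcal H^\infty$ contains a complemented copy of $B(\ell_2)$, and so fails the
approximation property.
\end{theorem}

\begin{proof}
Let $W=c_0\pox c_0\pox c_0\pox c_0$. Since $B_{c_0}$ is biholomorphic to
$\D\x B_{c_0}^4$, Lemma \ref{basic} and Proposition \ref{tensor} show that it stores
$\ell_1\pox W=\ell_1(W)$. By Lemma \ref{hilbert}, the space
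$Z_n=\ell_2^n\pox\ell_2^n$ of $n\x n$ matrices with the trace norm is a retract of $W$
with constant $K_G^2$. So $B_{c_0}$ stores $(\sum Z_n)_{\ell_1}$. The $Z_n$ increase to
a dense subspace of the trace class, and Proposition \ref{duals} applies.
\end{proof}

\section{Storage on Riemann surfaces}\label{surfaces}

Proposition \ref{duals} asks only that finite dimensional spaces be stored, with a
uniform constant and all at once. The proof of Theorem \ref{dirichlet} spent
infinitely many variables on this. We shall now do it with one.

We first specify the pieces from which the surface will be assembled. We then
study a smoothing of a finite union of lines, and show that the derivative at the
vanished singular point can still be recovered. This supplies the pieces, and it
remains to join them.

\subsection{Cells}

By an {\bf embedding} we mean a holomorphic immersion which is a homeomorphism onto
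its image.

\begin{definition}
Let $X$ be finite dimensional and let $\kappa>0$. A {\bf $\kappa$-cell} for $X$ is a
Riemann surface $Y$ with holomorphic maps $s\colon Y\to\C$, having finite fibres, and
$t\colon Y\to X$, which satisfy the following conditions. Here $Y(r)$ is the part of
$Y$ where $|s|<r$.
\begin{enumerate}[{\bf [C.1]}]
\item $Y(2)$ is connected, and $s$ restricts to a biholomorphism from the part of $Y$
where $|s|>1$ onto $\{z\in\C:|z|>1\}$;
\item $\|t\|\le2$ everywhere, and $\|t\|\le\kappa$ where $|s|\ge1$;
\item the restriction of $t$ to $Y(1)$ has a codereliction $\eta$ with $\|\eta\|\le3$,
such that $\eta(x)(h\circ s)=0$ for all $x\in X$ and $h\in\Hi(\D)$;
\item there are $\xi\in X^*$, with $\|\xi\|\le1$, and a finite set $E\subset\C$ such
that $(s,\xi\circ t)$ embeds $Y\setminus s^{-1}(E)$ in $\C^2$.
\end{enumerate}
\end{definition}

Thus, outside the unit disc, a cell is a copy of the plane on which $t$ is almost
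zero. Over the unit disc it stores $X$. The last condition will be needed only for
the domain in $\C^2$.

\subsection{Codereliction at a singular point}

Fix a norm on $X=\C^d$. Choose a finite set $\Lambda\subset\C$, with $0\in\Lambda$ and
$\Lambda=-\Lambda$, such that $N=\{c\in\Lambda^d:\|c\|\le1\}$ satisfies
\begin{equation}\label{norming}
\|\xi\|\le2\max_{c\in N}|\xi(c)|\qquad(\xi\in X^*).
\end{equation}
For this it is enough that $\Lambda$ contain the coordinates of the points of a
finite $\frac12$-net in the unit sphere. Let $m\ge2$ be the size of $\Lambda$. Choose
$0<\rho\le\frac14$ with $2\rho\|c\|\le1$ for all $c\in\Lambda^d$.

Put $Q(s,u)=\prod_{\lambda\in\Lambda}(u-\lambda s)$ and, for $\varepsilon\in\C^d$, let
$$C_\varepsilon=\{(s,t)\in\C\x X: Q(s,t_i)=\varepsilon_i\mbox{ for }i=1,\dots,d\}.$$
The curve $C_0$ is the union of the lines $t=sc$, for $c\in\Lambda^d$. We shall take
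$\varepsilon$ to be a regular value of the polynomial map $(s,t)\mapsto(Q(s,t_i))_i$,
so that $C_\varepsilon$ is a closed one dimensional submanifold. By Sard's theorem
there are such values arbitrarily near $0$. As $Q$ is monic in $u$, the projection
$s\colon C_\varepsilon\to\C$ is proper with finite fibres.

We write $o(1)$ for a quantity which tends to $0$ with $\varepsilon$, uniformly in all
the other variables. The data $X$, $\Lambda$ and $\rho$ remain fixed.

\begin{lemma}\label{sheets}
For sufficiently small $\varepsilon$:
\begin{enumerate}[(i)]
\item each $(s,t)\in C_\varepsilon$ has $t=sc+o(1)$ for some $c\in\Lambda^d$;
\item over $|s|>\rho/2$, the curve $C_\varepsilon$ is the disjoint union of the graphs
of holomorphic maps $\tau_c$, for $c\in\Lambda^d$. These satisfy $\tau_c(s)=sc+o(1)$,
and the $i$th coordinate of $\tau_c$ depends on $c$ only through $c_i$.
\end{enumerate}
\end{lemma}

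\begin{proof}
~
\begin{enumerate}[(i)]
\item One of the $m$ factors of $Q(s,t_i)$ has modulus at most $|\varepsilon_i|^{1/m}$.
\item The polynomial $Q(1,u)$ has simple roots. So for small $w$ the solutions of
$Q(1,u)=w$ are $m$ distinct holomorphic functions $u_\lambda(w)=\lambda+O(|w|)$. By
homogeneity, the solutions of $Q(s,t_i)=\varepsilon_i$ are
$$s\,u_\lambda(\varepsilon_is^{-m})=s\lambda+O(|\varepsilon_i|\,|s|^{1-m}),$$
and the error is $o(1)$ on $|s|>\rho/2$.\qedhere
\end{enumerate}
\end{proof}

We call the graph of $\tau_c$ the {\bf sheet} $c$. Let $C'$ be the part of
$C_\varepsilon$ where $|s|<2\rho$. For $f$ holomorphic on $C'$, let $b_j(f,c)$ be the
coefficient of $s^j$ in the Laurent series of $f(s,\tau_c(s))$ on the annulus
$\rho/2<|s|<2\rho$.

The number $b_1(f,c)$ stands in for the derivative of $f$ along the line $t=sc$. The
key point is that it is almost an affine function of $c$.

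\begin{lemma}\label{expansion}
Let $\varepsilon$ be a sufficiently small regular value, and let $f$ be holomorphic on
$C'$ with $|f|\le1$.
\begin{enumerate}[(i)]
\item There are unique holomorphic functions $a_k$ on $|s|<2\rho$, indexed by
$k\in\{0,\dots,m-1\}^d$, with
$$f(s,t)=\sum_ka_k(s)\,t^k\qquad\mbox{on $C'$.}$$
\item For $|s|=\rho$, each $a_k(s)$ is a linear combination of the values
$f(s,\tau_c(s))$. Its coefficients are independent of $f$, continuous in $s$, and
bounded independently of $\varepsilon$.
\item With $e_i$ the unit multi-indices, for every $c\in\Lambda^d$,
\begin{eqnarray*}
b_0(f,c)&=&a_0(0)+o(1),\\
b_1(f,c)&=&a_0'(0)+\sum_{i=1}^da_{e_i}(0)\,c_i+o(1).
\end{eqnarray*}
\end{enumerate}
\end{lemma}

\begin{proof}
~
\begin{enumerate}[(i)]
\item $C'$ is a closed submanifold of the Stein manifold $\{|s|<2\rho\}\x\C^d$. By
Cartan's theorem, $f$ extends to a holomorphic function on that manifold. Divide the
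extension successively by the monic polynomials $Q(s,t_i)-\varepsilon_i$ in the
variables $t_i$. The remainders, being given by Hermite's contour integral, are
holomorphic in the other variables. The final remainder has the required form and
agrees with $f$ on $C'$. Uniqueness follows from (ii) and the identity theorem.
\item For $|s|=\rho$, any such $a_k(s)$ solve the square system
$$\sum_ka_k(s)\,\tau_c(s)^k=f(s,\tau_c(s))\qquad(c\in\Lambda^d).$$
By Lemma \ref{sheets}, its matrix converges uniformly on this circle to $((sc)^k)_{c,k}$.
The latter is a Kronecker product of Vandermonde matrices with the distinct nodes
$s\lambda$, and so is invertible. Hence the inverse matrices exist and are uniformly
bounded.
\item By (ii) the $a_k$ are bounded on $|s|=\rho$, independently of $f$ and
$\varepsilon$. So on that circle
$$f(s,\tau_c(s))=\sum_ka_k(s)\,s^{|k|}c^k+o(1),$$
where $|k|=\sum k_i$. The sum on the right is holomorphic on the whole disc
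$|s|<2\rho$. Its Taylor coefficients of orders $0$ and $1$ are $a_0(0)$ and
$a_0'(0)+\sum_ia_{e_i}(0)c_i$. Integrating against $ds/(2\pi is)$ and $ds/(2\pi is^2)$
gives the two formulas.\qedhere
\end{enumerate}
\end{proof}

\begin{proposition}\label{cells}
Every finite dimensional space has a $\kappa$-cell, for every $\kappa>0$.
\end{proposition}

\begin{proof}
Let $Y$ be the open subset of $C_\varepsilon$ which is the union of
\begin{itemize}
\item the central part $C'$;
\item the sheets $c\in N$, over $\rho/2<|s|<1$;
\item the whole of the sheet $0$.
\end{itemize}
Let $s$ and $t$ be the two projections. We verify the conditions for a sufficiently
small regular value $\varepsilon$.
\begin{enumerate}[{\bf [C.1]}]
\item Over $|s|\ge1$ only the sheet $0$ is present, which gives the biholomorphism.
For connectedness, let $f$ be the indicator function of a component of $C'$. On each
sheet it is a constant, $0$ or $1$, and this constant is $b_0(f,c)$. By Lemma
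\ref{expansion} (iii) these constants differ by less than $1$, so they are equal. Now
$s$ is proper and open on $C'$, so every component maps onto the disc $|s|<2\rho$
and meets some sheet. It therefore meets them all, and $C'$ is connected. Both
$Y(2)$ and $Y$ are obtained from $C'$ by extending sheets over connected sets, so they
too are connected.

\item Apply Lemma \ref{sheets}. On $C'$ we have $\|t\|\le1+o(1)$ by the choice of
$\rho$. The same bound holds on the sheets $c\in N$ over $|s|<1$. On the sheet $0$ we
have $\|t\|=o(1)$.

\item For $f\in\Hi(Y(1))$, expand the restriction of $f$ to $C'$ as in Lemma
\ref{expansion}, and set
$$\eta(x)(f)=\sum_{i=1}^da_{e_i}(0)\,x_i .$$
Here $a_{e_i}(0)$ is the mean of $a_{e_i}$ over $|s|=\rho$. By Lemma \ref{expansion}
(ii), $\eta(x)$ is thus an integral over this circle of continuous linear combinations
of the $\varphi(s,\tau_c(s))$. So it lies in $S(Y(1))$.

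The functions $\xi\circ t$, for $\xi\in X^*$, and $h\circ s$ are their own expansions.
Hence $\eta(x)(\xi\circ t)=\xi(x)$ and $\eta(x)(h\circ s)=0$.

It remains to estimate the norm. Let $\|f\|_\infty\le1$ and $c\in N$, so that
$-c\in N$ as well. On the sheets $\pm c$ the function $f$ is holomorphic and bounded by
$1$ throughout $\rho/2<|s|<1$. Cauchy's estimate, on circles of radius tending to $1$,
gives $|b_1(f,\pm c)|\le1$. By Lemma \ref{expansion} (iii),
$$|\eta(c)(f)|=\tfrac12\,|b_1(f,c)-b_1(f,-c)|+o(1)\le1+o(1).$$
Applying (\ref{norming}) to the functional $x\mapsto\eta(x)(f)$ gives
$\|\eta\|\le2+o(1)$.

\item Choose $\xi$ of norm at most $1$ which is injective on $\Lambda^d$. For each $s$,
list with multiplicity the $m^d$ points $t$ with $(s,t)\in C_\varepsilon$. Let
$\Delta(s)$ be the product of the differences $\xi(t)-\xi(t')$ over all ordered pairs
of different positions in the list. It is symmetric in the roots of each
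$Q(s,\cdot)-\varepsilon_i$, and so is a polynomial in $s$. By Lemma \ref{sheets} (ii) it
is non-zero for large $|s|$. Let $E$ be its finite set of zeros. Near a value of $s$
outside $E$ all the roots are simple, so $C_\varepsilon$ is a finite disjoint union of
graphs, and $(s,\xi\circ t)$ carries these to disjoint graphs in $\C^2$. Thus it embeds
$C_\varepsilon\setminus s^{-1}(E)$, and hence also the open subset
$Y\setminus s^{-1}(E)$.\qedhere
\end{enumerate}
\end{proof}

\subsection{The main theorem}

We can now state the main result.

\begin{theorem}\label{main}
There are a connected open Riemann surface $R$ and a bounded pseudoconvex domain
$\Omega\subset\C^2$ such that each of $\Hi(R)$ and $\Hi(\Omega)$ contains a complemented
copy of $Z^*$, for every separable Banach space $Z$. In particular, neither has the
approximation property.
\end{theorem}

The Banach--Mazur compacta are totally bounded, so we may choose finite dimensional
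spaces $X_1,X_2,\dots$ such that every finite dimensional space is within
Banach--Mazur distance $2$ of infinitely many of them. Put $X=(\sum X_n)_{\ell_1}$.
Every $\ell_1$-sum of a sequence of finite dimensional spaces is then a retract of $X$.
By Proposition \ref{duals} and \cite{Sza}, it suffices to find $R$ and $\Omega$ which
store $X$. The next two lemmas do this.

For each $n\ge1$ take a $2^{-n}$-cell $(Y_n,s_n,t_n)$ for $X_n$, with its data $\eta_n$,
$\xi_n$ and $E_n$. Set
$$B=\{z:|\operatorname{Im}z|<2\},\qquad V_n=\{z:|z-5n|<2\},\qquad
V_0=B\setminus\bigcup_{n\ge1}\{z:|z-5n|\le1\}.$$
The sets $V_n$, for $n\ge0$, are an open cover of the strip $B$, and those with $n\ge1$
are disjoint. Define $R$ by gluing each $Y_n(2)$ to $V_0$, identifying a point $y$ where
$1<|s_n(y)|<2$ with $5n+s_n(y)$.

By {\bf [C.1]} the gluing maps are biholomorphic. There is a holomorphic map
$s\colon R\to B$ with $s^{-1}(V_0)=V_0$ and $s^{-1}(V_n)=Y_n(2)$, which shows that $R$ is
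Hausdorff. The pieces are connected and each meets $V_0$, so $R$ is a connected Riemann
surface. It is not compact, since $s$ is not constant.

\begin{lemma}
$R$ stores $X$ with constant $9$.
\end{lemma}

\begin{proof}
Each $t_n$ extends holomorphically from $Y_n(2)$ to $R$. At a point where $|s-5n|>1$,
give it the value $t_n(y)$, where $y$ is the unique point of $Y_n$ with $s_n(y)=s-5n$.

By {\bf [C.2]}, $\|t_n\|\le2$ on $Y_n(1)$ and $\|t_n\|\le2^{-n}$ on the rest of $R$. The
sets $Y_n(1)$ are disjoint and locally finite. So $t=(t_n)\colon R\to X$ is
holomorphic, with $\|t\|_\infty\le3$.

Regard $\eta_n$ as a map into $S(R)$, by means of the inclusion $Y_n(1)\subset R$. Put
$\eta((x_n))=\sum\eta_n(x_n)$, so that $\|\eta\|\le3$. Let $x\in X_n$ and $\xi\in X_k^*$.
If $k\ne n$, the restriction of $\xi\circ t_k$ to $Y_n(1)$ has the form $h\circ s_n$ with
$h\in\Hi(\D)$. Thus {\bf [C.3]} gives
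$$\eta_n(x)(\xi\circ t_k)=\begin{cases}\xi(x)&\mbox{if $k=n$,}\\0&\mbox{if $k\ne n$.}\end{cases}$$
This says that $t^\sharp\circ\eta=1_X$.
\end{proof}

For the domain we use Siu's theorem \cite{Siu}, in the following form (see also
\cite[Sections 3.1 and 3.3]{For}). If $M$ is a locally closed Stein submanifold of a
finite dimensional complex manifold, then every neighbourhood of $M$ contains a Stein
open neighbourhood which retracts holomorphically onto $M$.

\begin{lemma}
Some bounded pseudoconvex domain $\Omega\subset\C^2$ stores $X$ with constant $9$.
\end{lemma}

\begin{proof}
Let $E=\bigcup_{n\ge1}\big((5n+E_n)\cap V_n\big)$ and $R'=R\setminus s^{-1}(E)$. The set
removed is closed and discrete, so $R'$ is connected. By Riemann's theorem on removable
singularities, restriction $\Hi(R)\to\Hi(R')$ is an isometric isomorphism. It is the
adjoint of $S(R')\to S(R)$, which is therefore also an isometric isomorphism. So $R'$
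stores $X$ with constant $9$.

Put $w=\sum_n\xi_n\circ t_n$, a holomorphic function on $R$ bounded by $3$. We claim that
$(s,w)$ embeds $R'$ in $B\x\C$. As $s$ is one of the coordinates, this may be checked
over each $V_n$ separately. Over $V_0$ the map parametrizes a graph. Over $V_n$, for
$n\ge1$, we have
$$(s,w)=\big(5n+s_n,\ \xi_n\circ t_n+h_n\circ s_n\big),$$
where the holomorphic function $h_n$ collects the terms of $w$ other than the $n$th.
This is the embedding of {\bf [C.4]} followed by a biholomorphic shear and a
translation, which proves the claim.

The function $1/(z+3i)$ is injective and bounded on $B$. So $(1/(s+3i),w)$ embeds $R'$
as a bounded, locally closed submanifold of $\C^2$. Like every open Riemann surface, $R'$
is Stein. By Siu's theorem it has a bounded Stein neighbourhood which retracts
holomorphically onto it. Let $\Omega$ be the component of this neighbourhood which
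contains $R'$. It is pseudoconvex and has $R'$ as a holomorphic retract, so it stores
$X$ with the same constant.
\end{proof}

This completes the proof of Theorem \ref{main}.

\begin{remark}
The products $\Omega\x\D^k$ give bounded pseudoconvex examples in every dimension from
two upwards. Taking $Z=\ell_2$ shows that all these spaces also fail the
Dunford--Pettis property. Bourgain \cite{Bou} proved that $\Hi(\D)$ has that property.
So the first assertion of Theorem \ref{main} is false for the disc, and the
approximation problem there will need a different argument.
\end{remark}

\end{document}
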